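\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\TL}{\tilde O}
\newcommand{\LL}{\mathcal L}
\newcommand{\QU}{\textsc{Query}}
\title{Near Optimal Distance Labels for Two Edge Faults}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We give each vertex of an undirected, unweighted graph a label of $O(n\log^3 n)$ bits.
The labels of $s$ and $t$, with the names of any two failed edges, determine the exact
distance from $s$ to $t$ after the failures. The label length is optimal up to
logarithmic factors. For integer weights up to $W$, we obtain the tight bound
$\tilde\Theta(\min\{n^2,\sigma nW\})$ on the space of a dual fault-tolerant oracle for
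$\sigma$ terminals.

The previous bound, due to Bodwin and Parter, was $\TL(n^{3/2})$, and nothing better was
known even for one fixed pair. We also prove that in directed unweighted graphs one pair
can require $\Omega(n^{6/5})$ bits. Bodwin, Grandoni, Parter and Vassilevska Williams
[ICALP 2017] asked how much space one pair needs under $f$ faults. Our results complete
the list of cases in which near-linear space suffices for edge faults in unweighted
graphs: $f\le 2$ if the graph is undirected, and $f\le1$ if it is directed.
\end{abstract}

\section{Introduction}

Links in a network fail, and the distances between its nodes change when they do. Often
only a few nodes matter, such as the two ends of an important connection. It is natural
to ask how much of the network these nodes must remember to know their new distance.

Let $G$ be a simple graph with $n$ vertices. We study the following query.
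\begin{center}
$\QU(s,t,F)$: return the distance from $s$ to $t$ once the edges of $F$ are deleted.
\end{center}
A \emph{labeling scheme} assigns a bit string to each vertex. It must answer the query
from the label of $s$, the label of $t$ and the names of the endpoints of the edges in
$F$. Edges have no labels, and the graph is not available. A \emph{subset oracle} for a
set $S$ of terminals is one data structure that answers all queries with $s,t\in S$. A
\emph{single-pair oracle} does so for one fixed pair. The labels of the terminals form a
subset oracle, so upper bounds are strongest for labels and lower bounds are strongest
for oracles. Our measure is space. Table~\ref{tab} lists the relevant bounds, where
$\TL$ and $\tilde\Theta$ hide powers of $\log n$.

\begin{table}[ht]
\centering\small
\begin{tabular}{|l|c|l|c|c|}
\hline
Graph & Faults & Structure & Size & Ref\\
\hline
undirected & 1 & labels & $\TL(n)$ & \cite{BP}\\
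undirected & 2 & single-source subgraph & $O(n^{5/3})$ & \cite{Parter}\\
undirected & 2 & labels & $\TL(n^{3/2})$ & \cite{BP}\\
undirected & 2 & all-pairs oracle & $\TL(n^2)$ & \cite{DP,DG}\\
undirected & $\ge3$ & single-pair oracle & superlinear & \cite{BGPV}\\
undirected, arbitrary weights & 2 & single-pair oracle & $\tilde\Theta(n^2)$ & \cite{BGPV}\\
directed & 1 & single-pair subgraph & $\Theta(n)$ & \cite{BGPV}\\
\hline
undirected, weights $\le W\le n$ & 2 & labels & $\tilde\Theta(nW)$ & new\\
undirected, weights $\le W\le n$ & 2 & oracle for $\sigma$ terminals &
 $\tilde\Theta(\min\{n^2,\sigma nW\})$ & new\\
directed & 2 & single-pair oracle & $\Omega(n^{6/5})$ & new\\
\hline
\end{tabular}
\caption{Exact distances under edge faults. Graphs are unweighted unless stated.}
\label{tab}
\end{table}

Bodwin, Grandoni, Parter and Vassilevska Williams \cite[Question 4]{BGPV} asked for the
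size of a single-pair oracle under $f$ faults. They answered the question for arbitrary
weights. In unweighted graphs, linear size suffices for one fault, and they showed that
it does not suffice for three. For two faults they showed that a distance-preserving
\emph{subgraph} needs a superlinear number of edges, but the size of an oracle remained
open. Bodwin and Parter \cite{BP} later gave labels of $\TL(n^{3/2})$ bits for two
faults. We determine the answer in undirected graphs.

\begin{theorem}\label{thm:labels}
Every undirected graph with integer weights in $[1,W]$, where $W\le n$, has labels of
$O(nW\log^3 n)$ bits that answer $\QU(s,t,F)$ exactly whenever $|F|\le2$. The labels are
built deterministically in polynomial time, and a query takes $\TL(nW)$ time.
\end{theorem}

The bound is tight, and it remains tight for every number of terminals.

\begin{theorem}\label{thm:subset}
Let $2\le\sigma\le n$ and $1\le W\le n$. In undirected graphs with integer weights in
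$[1,W]$, the worst-case size of an exact oracle for $\sigma$ terminals and two edge
faults is $\tilde\Theta(\min\{n^2,\sigma nW\})$ bits. In particular, labels need
$\Omega(nW)$ bits.
\end{theorem}

Directed graphs behave differently.

\begin{theorem}\label{thm:directed}
In directed unweighted graphs, an exact single-pair oracle for two edge faults needs
$\Omega(n^{6/5})$ bits in the worst case. A subgraph that preserves these distances needs
$\Omega(n^{6/5})$ edges in the worst case.
\end{theorem}

We do not determine the exact exponent for directed graphs, or for three or more faults.
Also, as in \cite{BGPV}, query time is not our objective. The all-pairs oracles of
\cite{DP,DG} are larger, but they answer much faster.

\section{Overview}

We write $uv$ for the shortest path from $u$ to $v$, and $|uv|$ for its length. The
distance from $u$ to $v$ after deleting $F$ is $|uv\diamond F|$, which may be infinite.

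\subsection{Overview of the approach in \cite{BP}}

The restoration lemma of Afek et al.\ \cite{Afek} says that, in an undirected unweighted
graph, a shortest path avoiding $f$ edges is a concatenation of at most $f+1$ shortest
paths of the original graph. Bodwin and Parter use a refinement of it to split such a
path into two parts, one starting at $s$ and one ending at $t$, each of which depends on
fewer faults. For two faults, the label of $s$ can then be a subgraph that preserves all
distances from $s$ under one fault. Such a subgraph may need $\Omega(n^{3/2})$ edges
\cite{PP}. A shorter label must therefore discard most of this information.

A related reduction appears in recent work of Nogler and Vassilevska Williams \cite{NV}.
As we recall it, they bound the \emph{time} to compute all two-fault distances of one pair
in an undirected graph by the time to compute single-source, single-fault distances. We
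do not use their result, and we claim no novelty for the general idea of combining
single-fault distances from $s$ and from $t$. Our contribution is to show that a
near-linear amount of this information, chosen for each vertex separately, is enough.

\subsection{Overview of our approach}

Call $\Delta_s(z,e)=|sz\diamond e|-|sz|$ the \emph{excess} of $z$ from $s$ under the
fault $e$. Let $R$ be a shortest $s$--$t$ path that avoids two faults. The difficult part
of $R$ consists of vertices whose shortest paths to $s$ and to $t$ are both broken. We
first show that on this part one fault $e$ is responsible for the side of $s$, and the
other fault $e'$ for the side of $t$.

For such a vertex $z$, we would like to return $|sz\diamond e|+|zt\diamond e'|$. This can
be too small, because the first path may use $e'$. We show that the sum is safe whenever
\[
\Delta_s(z,e)\le\Delta_t(z,e'),
\]
possibly after exchanging $s$ and $t$. The test involves only the two numbers being read.

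As we walk along $R$, the excess of the prefix grows and the excess of the suffix shrinks,
each by at most $2W$ per edge. If the two cross after $k$ steps of the difficult part,
then all $k$ vertices before the crossing pass the test, and all have excess $O(kW)$.
Thus a large excess comes with many usable vertices. It is enough to keep excesses up to
$O(2^iW)$ at about $n/2^i$ landmarks, for each $i$. This takes $\TL(nW)$ space per level.

The accounting in which $\TL(n/2^i)$ landmarks each pay for $O(2^i)$ values is the one
used by Dey and Gupta \cite{DG}. We store the excesses with pivots and breakpoints, a
technique of Bil\`o, Cohen, Friedrich and Schirneck \cite{BCFS}.

\section{Preliminaries}

Until Section~\ref{sec:lower}, $G$ is undirected, with integer weights $w(e)\in[1,W]$ and
$W\le n$. We treat each connected component separately, so we assume that $G$ is
connected. A word has $O(\log n)$ bits.

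To break ties, add $2^{-j}$ to the weight of the $j$th edge, and let $uv$ be the unique
shortest path under these weights. It is also shortest under $w$, and all lengths below
refer to $w$. The chosen paths are closed under reversal and under taking subpaths. Those
that start at $s$ form a tree $T_s$. In particular, $st$ lies in both $T_s$ and $T_t$. A
path is \emph{intact} if it contains no edge of $F$. We write $R[u,v]$ for the subpath of
$R$ from $u$ to $v$.

For each query with $|F|\le2$ and a finite answer, fix one shortest $s$--$t$ path that
avoids $F$. We call it the \emph{replacement path} of the query.

\begin{definition}[Landmarks]\label{def:landmarks}
Let $\LL_0=V$. For $1\le i\le\log_2 n$, let $\LL_i$ be a set of $O((n/2^i)\log n)$
vertices that contains one of every $2^i$ consecutive vertices of every replacement path.
Put $\tau_i=12W\cdot2^i$.
\end{definition}

There are $O(n^7)$ sets to hit, each of size $2^i$. Hence the greedy hitting set
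algorithm finds $\LL_i$ in polynomial time.

\section{Labels for two faults}\label{sec:labels}

For a source $s$, a fault set $F$ and a vertex $z$, let $\lambda(z)$ be the least of the
following numbers, or $\infty$ if there are none:
\begin{itemize}
\item $|sz|$, if $sz$ is intact;
\item $|sx|+w(x,z)$, for each edge $(x,z)\notin F$ such that $sx$ is intact.
\end{itemize}
A finite $\lambda(z)$ is the length of an intact walk from $s$ to $z$.

The label of $s$ has three parts. Section~\ref{sec:space} explains how to store them.
\begin{enumerate}
\item[(L1)] The tree $T_s$, the distances from $s$, and the sets $\LL_i$.
\item[(L2)] For each level $i$, a table that gives $\min\{\Delta_s(z,e),\tau_i+1\}$ for
every $z\in\LL_i$ and every edge $e$.
\item[(L3)] A set of edges from which $\lambda(z)$ can be computed for every $z$ and
every $F$ with $|F|\le2$.
\end{enumerate}
We say that $\Delta_s(z,e)$ is \emph{known} if, for some $i$, we have $z\in\LL_i$ and
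$\Delta_s(z,e)\le\tau_i$. In that case the label of $s$ gives $|sz\diamond e|$.

\begin{definition}[Exposed and aligned vertices]
A vertex $z$ is \emph{exposed} if neither $sz$ nor $zt$ is intact. It is
\emph{$(s,t)$-aligned} if the faults can be named $F=\{e,e'\}$, with $e\ne e'$, so that
$e$ is the only fault on $sz$ and $e'$ is the last fault on $zt$.
\end{definition}

Whenever we discuss an aligned vertex, $e$ and $e'$ have this meaning. Note that $zt$ may
also contain $e$. The query algorithm forms the following candidates for each vertex $z$.
\begin{enumerate}
\item[(C1)] $\lambda(z)+|zt|$, if $zt$ is intact.
\item[(C2)] $\lambda(z)+|zt\diamond e'|$, if $z$ is $(s,t)$-aligned and $\Delta_t(z,e')$
is known.
\item[(C3)] $|sz\diamond e|+|zt\diamond e'|$, if $z$ is $(s,t)$-aligned, both
$\Delta_s(z,e)$ and $\Delta_t(z,e')$ are known, and $\Delta_s(z,e)\le\Delta_t(z,e')$.
\end{enumerate}
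It forms the same candidates with $s$ and $t$ exchanged. It returns the least candidate,
or $\infty$ if there is none.

\section{Finding aligned vertices}

We show that the exposed vertices of a replacement path are all aligned in the same way.
We use one observation repeatedly:
\begin{equation}\label{eq:dir}
\text{the paths $sz$ and $zt$ never traverse an edge in the same direction.}
\end{equation}
Indeed, if both went from $u$ to $v$, the first would give $|vz|<|uz|$ and the second
would give $|zu|<|zv|$.

\begin{lemma}\label{lem:aligned}
Suppose that $st$ is not intact, and let $R$ be the replacement path. Either all exposed
vertices of $R$ are $(s,t)$-aligned, or all are $(t,s)$-aligned.
\end{lemma}

\begin{proof}
Let $e_1$ be the first fault on $st$. A path $sz$ or $zt$ that contains an edge of $st$
traverses it in the direction of $st$. So, by \eqref{eq:dir}, each edge of $st$ lies on
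at most one of $sz$ and $zt$. If $F=\{e_1\}$, no vertex is exposed. Assume from now on
that $F=\{e_1,e_2\}$.

\emph{Both faults lie on $st$.} Let $z$ be exposed. If $sz$ contains $e_2$, it also
contains the earlier edge $e_1$. Hence $sz$ contains $e_1$ in any case, and in the same
way $zt$ contains $e_2$. Then $sz$ avoids $e_2$ and $zt$ avoids $e_1$. So $z$ is
$(s,t)$-aligned.

\emph{The fault $e_2$ is not on $st$.} Say that an exposed vertex $z$ has \emph{type 1} if
$sz$ contains $e_2$ but not $e_1$, and \emph{type 2} if $zt$ contains $e_2$ but not $e_1$.
Since $e_1$ misses one of the two paths, every exposed vertex has at least one type.

We claim that $R$ cannot contain both a vertex $z$ of type 1 and a vertex $z'$ of type 2,
where $z=z'$ is allowed. Suppose it does. Let $sz$ traverse $e_2$ from $c$ to $d$.

If $z't$ traverses $e_2$ from $d$ to $c$, then $sc$ and $ct$ are both intact, and
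\[
|sc|+|ct|<|sd|+|dt|\le|sd|+|dz|+|zt|=|sz|+|zt|\le|R|.
\]
This contradicts the choice of $R$.

So $z't$ traverses $e_2$ from $c$ to $d$. Every path to $t$ in $T_t$ that contains $e_2$
uses this direction. By \eqref{eq:dir}, $zt$ avoids $e_2$, and hence it contains $e_1$.
Likewise $sz'$ contains $e_1$. Let $st$ traverse $e_1$ from $a$ to $b$, and put
$\phi(v)=|sv|-|vt|$. By the triangle inequality, $\phi$ does not decrease along a shortest
path from $s$, or along a shortest path to $t$. It increases strictly along $st$. Following
$sz$, $zt$, $st$, $sz'$, $z't$ and $sz$ in turn, we get
\[
\phi(d)\le\phi(z)\le\phi(a)<\phi(b)\le\phi(z')\le\phi(c)\le\phi(d),
\]
a contradiction. This proves the claim.

By symmetry, assume that no exposed vertex of $R$ has type 2, and let $z$ be any one of
them. Then $e_2$ is the only fault on $sz$, and $zt$ contains $e_1$. After $e_1$, the path
$zt$ follows $st$, which avoids $e_2$. So $z$ is $(s,t)$-aligned.
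\end{proof}

\section{From an aligned vertex to an intact walk}

In this section we prove that no candidate is too small. On the side of $t$, ignoring the
fault $e$ does no harm.

\begin{lemma}\label{lem:right}
Let $z$ be $(s,t)$-aligned. Then
\[
|zt\diamond e'|=|zt\diamond F|\qquad\text{or}\qquad|st\diamond F|<|sz|+|zt\diamond e'|.
\]
If $z$ lies on the replacement path, the first alternative holds.
\end{lemma}

\begin{proof}
The first alternative holds if $|zt\diamond e'|=\infty$. Otherwise, let $Q$ be a shortest
$z$--$t$ path that avoids $e'$. If $Q$ avoids $e$, we are done.

Suppose that $Q$ contains $e$, and let $sz$ traverse $e$ from $c$ to $d$. The path $zd$ is
intact, and $|zd|<|zc|$. As $Q$ is shortest in $G-e'$, it reaches $d$ before $c$. Then $sc$
followed by $Q[c,t]$ is intact, and its length is less than $|sz|+|Q|$. This is the second
alternative.

If $z$ lies on the replacement path, then
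$|st\diamond F|=|sz\diamond F|+|zt\diamond F|\ge|sz|+|zt\diamond e'|$, which excludes the
second alternative.
\end{proof}

On the side of $s$, we need the comparison of excesses in (C3).

\begin{lemma}\label{lem:left}
Let $z$ be $(s,t)$-aligned, with $\Delta_s(z,e)\le\Delta_t(z,e')<\infty$. Then
\[
|sz\diamond e|=|sz\diamond F|\qquad\text{or}\qquad|st\diamond F|\le|sz\diamond e|+|zt|.
\]
\end{lemma}

\begin{proof}
Let $P$ be a shortest $s$--$z$ path that avoids $e$. If $P$ avoids $e'$, we are done.
Otherwise, let $zt$ traverse $e'$ from $a$ to $b$. The path $bt$ is intact, because $e'$
is the last fault on $zt$.

If $P$ traverses $e'$ from $b$ to $a$, then $P[s,b]$ followed by $bt$ is intact. Its length
is at most $|P|+|zt|$, which gives the second alternative.

If $P$ traverses $e'$ from $a$ to $b$, then the reverse of $P[b,z]$ followed by $bt$ is a
$z$--$t$ walk that avoids $e'$. Therefore
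\begin{align*}
|zt\diamond e'|
&\le\bigl(|P|-|sa|-w(e')\bigr)+\bigl(|zt|-|za|-w(e')\bigr)\\
&\le|P|-|sz|+|zt|-2w(e').
\end{align*}
This says $\Delta_t(z,e')\le\Delta_s(z,e)-2w(e')$, contrary to our assumption.
\end{proof}

\begin{lemma}\label{lem:sound}
Every candidate is at least $|st\diamond F|$.
\end{lemma}

\begin{proof}
A finite candidate (C1) is the length of an intact walk. For an aligned $z$, either
alternative of Lemma~\ref{lem:right} implies
\begin{equation}\label{eq:right}
|st\diamond F|\le|sz\diamond F|+|zt\diamond e'|.
\end{equation}
This covers (C2), since $\lambda(z)\ge|sz\diamond F|$. For (C3), apply
Lemma~\ref{lem:left}. In its first alternative we use \eqref{eq:right}, and in its second
we use $|zt|\le|zt\diamond e'|$. The candidates with $s$ and $t$ exchanged are symmetric.
\end{proof}

\section{From aligned vertices to a landmark}

We now show that the labels contain enough information to reach the correct value.

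\begin{lemma}\label{lem:complete}
If $|st\diamond F|$ is finite, some candidate is at most $|st\diamond F|$.
\end{lemma}

\begin{proof}
If $st$ is intact, use (C1) with $z=t$. Otherwise, let $R$ be the replacement path. Let
$x$ be the last vertex of $R$ with $sx$ intact, and let $y$ be the first vertex of
$R[x,t]$ with $yt$ intact. If $y$ is $x$ or the successor of $x$, then
$\lambda(y)\le|R[s,y]|$, and (C1) with $z=y$ is at most $|R|$.

In the remaining case, write $R[x,y]=z_0,z_1,\dots,z_{r+1}$ with $r\ge1$. The vertices
$z_1,\dots,z_r$ are exposed, so Lemma~\ref{lem:aligned} applies to them. From here on we
use only that $sz_0$ and $z_{r+1}t$ are intact and that the vertices between them are
aligned. After exchanging $s$ with $t$ and reversing $R$ if necessary, we may therefore
assume that $z_1,\dots,z_r$ are $(s,t)$-aligned. Define
\[
\alpha_j=|R[s,z_j]|-|sz_j|,\qquad\beta_j=|R[z_j,t]|-|z_jt|.
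\]
These numbers are nonnegative, and $\alpha_0=\beta_{r+1}=0$. The triangle inequality gives
\[
0\le\alpha_{j+1}-\alpha_j\le2W,\qquad0\le\beta_j-\beta_{j+1}\le2W.
\]
For $1\le j\le r$, the path $R[s,z_j]$ avoids $e$, and Lemma~\ref{lem:right} gives
$|z_jt\diamond e'|=|R[z_j,t]|$. Hence
\begin{equation}\label{eq:excess}
\Delta_s(z_j,e)\le\alpha_j,\qquad\Delta_t(z_j,e')=\beta_j.
\end{equation}

Let $k\in\{0,\dots,r\}$ be the largest index with $\alpha_k\le\beta_k$. It exists because
$\alpha_0=0$. By the maximality of $k$, or by $\beta_{r+1}=0$ when $k=r$,
\[
\beta_{k+1}\le\alpha_{k+1}\le2W(k+1).
\]

Suppose that $k=0$. Then $\Delta_t(z_1,e')\le2W\le\tau_0$, and this value is known because
$\LL_0=V$. Also $\lambda(z_1)\le|R[s,z_1]|$, because $sz_0$ is intact. So (C2) with
$z=z_1$ is at most $|R|$.

Suppose that $k\ge1$, and choose $i$ with $2^i\le k<2^{i+1}$. For every $1\le j\le k$,
\[
\alpha_j\le\alpha_k\le\beta_k\le\beta_j\le\beta_{k+1}+2Wk\le6Wk\le\tau_i.
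\]
By Definition~\ref{def:landmarks}, one of these vertices $z_j$ belongs to $\LL_i$. By
\eqref{eq:excess}, both of its excesses are known, and
$\Delta_s(z_j,e)\le\Delta_t(z_j,e')$. So (C3) is formed for $z_j$, and it is at most $|R|$.
\end{proof}

Lemmas~\ref{lem:sound} and~\ref{lem:complete} show that the query algorithm is exact. This
includes the case $|st\diamond F|=\infty$, in which no candidate is finite.

\section{Space required by the labels}\label{sec:space}

Part (L1) takes $O(n\log n)$ words. We bound the other two parts separately.

\subsection{The tables of excesses}

\begin{lemma}\label{lem:table}
The table of level $i$ in (L2) can be stored in $O(nW\log n)$ words.
\end{lemma}

\begin{proof}
Measure depth in $T_s$ by the number of edges. Some residue class of depths modulo $2^i$
contains at most $n/2^i$ vertices. Let $Z$ consist of this class, the root $s$, and
$\LL_i$. Then $|Z|=O((n/2^i)\log n)$. Each $z\in Z\setminus\{s\}$ has a nearest proper
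ancestor $p(z)\in Z$, at most $2^i$ edges above it. We describe the data for $z$, with all
values truncated at $\tau_i+1$.

If $e$ is not on $sz$, then $\Delta_s(z,e)=0$. For the at most $2^i$ edges between $p(z)$
and $z$, we store $\Delta_s(z,e)$ directly.

Now let $e$ lie between $s$ and $p(z)$. Let $I_e$ be the segment of $sz$ that starts with
$e$ and ends at $p(z)$, and put $\mu_z(e)=|sz\diamond I_e|-|sz|$, where all edges of $I_e$
are deleted. We claim that
\begin{equation}\label{eq:rec}
\Delta_s(z,e)=\min\{\Delta_s(p(z),e),\ \mu_z(e)\}.
\end{equation}
The left side is at most the first term, since a path to $p(z)$ can be extended along the
tree. It is at most the second term, since $e\in I_e$.

For the other direction, assume that the left side is finite, and let $P$ be a shortest
$s$--$z$ path avoiding $e$. If $P$ uses no edge of $I_e$, then
$\mu_z(e)\le\Delta_s(z,e)$. Otherwise $P$ contains a vertex $u$ of $I_e$ that lies below
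$e$. Follow $P$ to $u$ and then the tree to $p(z)$. This walk avoids $e$, and so
\[
\Delta_s(p(z),e)\le|P[s,u]|-|su|\le|P|-|sz|.
\]
Here the last step uses $|sz|=|su|+|uz|$. This proves \eqref{eq:rec}, which remains true
after truncation.

As $e$ moves away from $s$, the segment $I_e$ shrinks, so $\mu_z(e)$ does not increase. Its
truncation is an integer in $[0,\tau_i+1]$. It therefore consists of at most $\tau_i+2$
constant runs. We store the value and the starting depth of each run.

Each vertex of $Z$ uses $O(2^i+\tau_i)=O(2^iW)$ words, for a total of $O(nW\log n)$.
\end{proof}

\subsection{The edges that determine $\lambda$}

The next lemma is the special case for trees of the fault-tolerant reachability bound of
Baswana, Choudhary and Roditty \cite{BCR}. We include its short proof.

\begin{lemma}\label{lem:rep}
Let $Y$ be a set of leaves of a rooted tree, and let $f\ge0$. There is a subset
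$Y_f\subseteq Y$ of size at most $2^f$ with the following property. If some leaf of $Y$
remains connected to the root after at most $f$ edges are deleted, then so does some leaf
of $Y_f$.
\end{lemma}

\begin{proof}
If $|Y|\le1$, take $Y$. If $f=0$, take any one leaf. Otherwise, let $u$ be the lowest
common ancestor of $Y$. Let $Y'$ be the leaves of $Y$ below one child of $u$ that has such
leaves, and let $Y''=Y\setminus Y'$. Both sets are nonempty, and their paths from $u$
share no edge. Take $Y_f=Y'_{f-1}\cup Y''_{f-1}$.

Suppose that some leaf of $Y$ survives. Then the path from the root to $u$ has no deleted
edge. If the paths to one of the two sets have no deleted edge, the chosen leaves of that
set survive. Otherwise the paths to each set contain at most $f-1$ deleted edges, and we
apply induction to the set that contains the surviving leaf.
\end{proof}

\begin{lemma}\label{lem:entry}
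Part (L3) can be stored in $O(nW)$ words.
\end{lemma}

\begin{proof}
Edges of $T_s$ can be ignored in the second item of the definition of $\lambda(z)$. Indeed,
if $(x,z)\notin F$ is a tree edge and $sx$ is intact, then $sz$ is intact and is no longer
than $|sx|+w(x,z)$.

For a non-tree edge $(x,z)$, the number $|sx|+w(x,z)-|sz|$ is an integer in $[0,2W]$. Fix
$z$ and one such integer. For each non-tree edge $(x,z)$ with this value, attach a new leaf
to $x$ in $T_s$, using a copy of that edge. Each edge of $G$ occurs at most once in the
resulting tree. The leaf of $(x,z)$ remains connected to $s$ exactly when $sx$ is intact
and $(x,z)\notin F$. By Lemma~\ref{lem:rep} with $f=2$, four of these edges are enough to
decide whether the value is available.

We store these edges with their weights, for every $z$ and every value. This is at most
$4n(2W+1)$ edges.
\end{proof}

There are $O(\log n)$ levels. A label therefore has $O(nW\log^2n)$ words, that is,
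$O(nW\log^3n)$ bits.

\section{Time taken by the \QU\ algorithm}

One traversal of each of $T_s$ and $T_t$ records, for every $z$, which faults lie on $sz$
and on $zt$, and in which order. This identifies the intact paths and the aligned vertices.
One scan of (L3) gives all values $\lambda(z)$. For each fault and each level, we evaluate
\eqref{eq:rec} on $Z$ from the root downwards, scanning each stored list once. We can then
form all candidates. The total time is linear in the number of words in the two labels.

Every stored number is found by a shortest path computation, and the landmarks and the sets
of Lemma~\ref{lem:rep} are found in polynomial time. This completes the proof of
Theorem~\ref{thm:labels}.

\section{Lower bounds}\label{sec:lower}

In each construction, a set of optional edges can be recovered from the answers to the
queries. Different choices then need different oracles, so some choice needs at least as
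many bits as there are optional edges, up to an additive constant. We add isolated vertices
when needed to reach exactly $n$ vertices.

\subsection{Undirected graphs}

We use the standard gadget of \cite{PP,Parter,BGPV}, with weights. A \emph{comb} of order
$q$ has a spine $p_1,\dots,p_{q+1}$ of unit edges, with root $p_1$. For each $i\le q$, a
leaf $u_i$ is joined to $p_i$ by a new path of total weight $2(q-i)+1$. Such a path needs
at most $\lceil2q/W\rceil$ edges, so the comb has $O(q+q^2/W)$ vertices. The leaf $u_i$ is
at distance $2q-i$ from the root. After $(p_i,p_{i+1})$ is deleted, $u_i$ is the unique
nearest leaf that the root can still reach within the comb.

\begin{proof}[Proof of Theorem~\ref{thm:subset}]
For the upper bound, store the labels of the terminals or the whole graph, whichever is
smaller.

For the lower bound, take $k$ left combs and $k$ right combs, all of order $q$. We can
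choose $k=\Theta(\sigma)$ with $2k\le\sigma$, and
$q=\Theta(\min\{n/k,\sqrt{nW/k}\})$, so that they have at most $n$ vertices in total. The
roots are terminals. Between every left leaf and every right leaf there is an optional edge
of weight one.

Let $s$ be a left root and $t$ a right root. Delete the $i$th spine edge in the comb of
$s$ and the $j$th spine edge in the comb of $t$. An $s$--$t$ path has length at least
$2q-i$ before its first optional edge, and at least $2q-j$ after its last one. Hence the
distance equals $(2q-i)+1+(2q-j)$ exactly when the edge between the $i$th leaf of $s$ and
the $j$th leaf of $t$ is present.

So all $(kq)^2=\Omega(\min\{n^2,\sigma nW\})$ optional edges can be recovered. The bound
for labels is the case $\sigma=2$.
\end{proof}

\begin{remark}
A third fault rules out near-linear size, as shown in \cite{BGPV}. For completeness, here
is a proof with the two-level gadget of \cite{Parter}. Take $W=1$ and a spine
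$p_1,\dots,p_{q+1}$ with $s=p_1$. For each $i\le q$, join $p_i$ by a new path to the root
of a comb of order $q$, placing that root at distance $q(q-i+1)$ from $s$. This uses
$O(q^3)$ vertices. Deleting $(p_i,p_{i+1})$ and the $j$th spine edge of the $i$th comb makes
the $j$th leaf of that comb the unique nearest reachable leaf. Join these $q^2$ leaves by
optional edges to the leaves of a comb of order $\lfloor q^{3/2}\rfloor$ rooted at $t$. As
above, three faults recover each of the $\Omega(q^{7/2})=\Omega(n^{7/6})$ optional edges.
\end{remark}

\subsection{Directed graphs}

In a directed graph, many spines can feed into the same long paths without creating
shortcuts between the spines. We use this to avoid paying for a separate path at each spine
vertex.

\begin{proof}[Proof of Theorem~\ref{thm:directed}]
Put $A=q$, $B=q^2$, $K=q^3$ and $N=AB$. The graph consists of the following directed paths
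and arcs.
\begin{itemize}
\item A \emph{main path} $s=v_0,v_1,\dots,v_N=t$.
\item For each $1\le a\le A$, a \emph{spine} $u_{a,1},\dots,u_{a,K+1}$. A new path of length
$D_a-(a-1)B$ leads from $v_{(a-1)B}$ to $u_{a,1}$, where $D_a=N+(A-a)K$.
\item For each $1\le b\le B$, a \emph{line} $\ell_{b,1},\dots,\ell_{b,2K+2N}$. It has an arc
from $\ell_{b,2K+2j}$ to $v_j$ for each $1\le j\le N$ with $j\equiv b\pmod B$.
\item For each $a$, each $b$ and each $1\le p\le K$, an optional arc from $u_{a,p}$ to
$\ell_{b,2p}$.
\end{itemize}
There are $O(A(N+AK)+B(K+N))=O(q^5)$ vertices and $ABK=q^6$ optional arcs.

A path can leave the main path and return to it only by an \emph{excursion}. An excursion
starts at some $v_i$ with $i=(a-1)B$, follows spine $a$ to some $u_{a,p}$, follows a line,
and ends at some $v_j$. Its length is
\[
D_a-p+2K+2j+1-i,
\]
which exceeds $j-i$. Consequently, every path from $v_i$ to $v_j$ has length at least
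$j-i$, for all $i$ and $j$. An $s$--$t$ path that contains the excursion above thus has
length at least
\[
\Phi(a,p,j)=D_a-p+j+(2K+N+1).
\]
Equality holds when the rest of the path follows the main path.

Fix $(a,p,b)$ and let $j=(a-1)B+b$. Delete the arcs $(v_{j-1},v_j)$ and
$(u_{a,p},u_{a,p+1})$. If the optional arc $(u_{a,p},\ell_{b,2p})$ is present, it gives an
intact path of length $\Phi(a,p,j)$.

Conversely, every intact $s$--$t$ path contains an excursion that starts before $v_j$ and
ends at or after $v_j$. Let its parameters be $(a',p',j')$. Then $a'\le a$ and $j'\ge j$.
If $a'<a$, then $D_{a'}-p'\ge D_a>D_a-p$. If $a'=a$, the second fault forces $p'\le p$. So
$\Phi(a',p',j')\ge\Phi(a,p,j)$, with equality only when $(a',p',j')=(a,p,j)$. In that case
the excursion uses line $b$, because no other line has an arc to $v_j$.

Thus the distance is $\Phi(a,p,j)$ exactly when the arc $(u_{a,p},\ell_{b,2p})$ is present.
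An oracle needs $\Omega(q^6)=\Omega(n^{6/5})$ bits. When all optional arcs are present, the
same argument shows that a subgraph preserving these distances must keep every one of them.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Afek} Y.~Afek, A.~Bremler-Barr, H.~Kaplan, E.~Cohen and M.~Merritt. Restoration by
path concatenation: fast recovery of MPLS paths. \emph{Distributed Computing} 15(4), 2002.
\bibitem{BCR} S.~Baswana, K.~Choudhary and L.~Roditty. Fault tolerant subgraph for single
source reachability: generic and optimal. STOC 2016.
\bibitem{BCFS} D.~Bil\`o, S.~Cohen, T.~Friedrich and M.~Schirneck. Near-optimal
deterministic single-source distance sensitivity oracles. ESA 2021.
\bibitem{BGPV} G.~Bodwin, F.~Grandoni, M.~Parter and V.~Vassilevska Williams. Preserving
distances in very faulty graphs. ICALP 2017. arXiv:1703.10293.
\bibitem{BP} G.~Bodwin and M.~Parter. Restorable shortest path tiebreaking for edge-faulty
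graphs. \emph{Journal of the ACM}, 2023.
\bibitem{DG} D.~Dey and M.~Gupta. Near optimal dual fault tolerant distance oracle.
arXiv:2406.19709, 2024.
\bibitem{DP} R.~Duan and S.~Pettie. Dual-failure distance and connectivity oracles.
SODA 2009.
\bibitem{NV} J.~Nogler and V.~Vassilevska Williams. Undirected replacement paths: dual fault
reduces to single source. Preprint, 2026. Cited from memory.
\bibitem{Parter} M.~Parter. Dual failure resilient BFS structure. PODC 2015.
\bibitem{PP} M.~Parter and D.~Peleg. Sparse fault-tolerant BFS trees. ESA 2013.
\end{thebibliography}
\end{document}
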